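\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

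\begin{document}
\title[The zeroth law with a fixed smooth force]{The zeroth law of turbulence on the three-dimensional torus with a fixed smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth, time-periodic body force on $\T^3$, independent of the viscosity, with the following property. Along a sequence of viscosities tending to zero, the Navier--Stokes equations have smooth, time-periodic solutions of zero mean whose velocity is uniformly bounded and whose mean energy dissipation is bounded away from zero. Thus the Doering--Foias scaling of the dissipation is attained by a single smooth force. We also obtain ergodic measures for the randomly forced Navier--Stokes equations that dissipate anomalously while the law of the forcing stays fixed.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
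We study the forced Navier--Stokes equations on $\T^3:=\R^3/2\pi\Z^3$,
\begin{equation}\label{eq:NS}\tag{NS}
\begin{cases}
\partial_tu+\dvg(u\otimes u)+\nabla p=\nu\Delta u+f,\\
\dvg u=0.
\end{cases}
\end{equation}
Write $\langle\cdot\rangle$ for the average over space and long times, and set $U^2:=\langle|u|^2\rangle$ and $\varepsilon:=\nu\langle|\nabla u|^2\rangle$. The \emph{zeroth law of turbulence} predicts that, for a given large-scale force, $U$ stays bounded and $\varepsilon$ stays positive as $\nu\to0$. It is the basic postulate of Kolmogorov's theory, see \cite{Fr95}. Doering and Foias \cite{DF02} proved the upper bound $\varepsilon\le c_1\nu U^2+c_2U^3$, with constants depending only on the shape of the force. The difficulty is to find solutions for which $\varepsilon$ is really of order $U^3$.

The first examples of anomalous dissipation for \eqref{eq:NS} are due to Bru\`e and De Lellis \cite{BDL23}, who built on the $2\frac12$-dimensional flows of Jeong and Yoneda \cite{JY21}. They work on a finite time interval, with forces that depend on $\nu$ and are bounded in $C_tC^\alpha_x$ for $\alpha<1$, and they ask in \cite[Question 2.1]{BDL23} whether the dependence on $\nu$ can be removed. Later works obtained Onsager-critical bounds \cite{BCCDLS,CP26}, time-independent forces \cite{JS24} and other geometries \cite{Li26}. The closest result to ours is that of Cheskidov \cite{Ch23}. He treats long-time averages and saturates the Doering--Foias bound with time-periodic solutions, whose forces $f^\nu$ converge in $C_tL^2_x$. In all these constructions the force itself stirs the fluid at arbitrarily small scales, and the limiting force is not smooth.

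A second line of work concerns statistically stationary solutions. Hofmanov\'a, Zhu and Zhu \cite{HZZ25} constructed non-unique ergodic measures for the stochastic Euler and Navier--Stokes equations in classes of weak solutions without energy inequality. Pappalettera and Triggiano \cite{PT25} constructed ergodic measures on strictly dissipative solutions of the Euler equations, driven by a random force of class $C_tC^{2\alpha}_x$ with $\alpha<1/7$. They point out that the measures of physical interest should originate from the viscous equations. This raises the question addressed here: can a stationary state of \eqref{eq:NS}, with a given smooth forcing and bounded energy, dissipate at a rate that does not vanish with the viscosity?

\begin{thm}\label{thm:main}
There exist a divergence-free, zero-mean force $f\in C^\infty(\R\times\T^3,\R^3)$, a constant $C$, a sequence $\nu_n\to0$, and smooth zero-mean solutions $(u_n,p_n)$ of \eqref{eq:NS} with viscosity $\nu_n$ and force $f$, such that $f$, $u_n$, $p_n$ are $2\pi$-periodic in time and
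\begin{equation}\label{eq:main}
\|u_n\|_{L^\infty(\R\times\T^3)}\le C,\qquad \nu_n\langle|\nabla u_n|^2\rangle\ge\frac1{100}\qquad\text{for every }n.
\end{equation}
The viscosities $\nu_n$ can be extracted from any given sequence of positive numbers tending to zero.
\end{thm}

Since $\varepsilon=\langle f\cdot u_n\rangle\le\|f\|_{L^\infty}U$, the Reynolds number $U/\nu_n$ tends to infinity while $\varepsilon/U^3$ stays between two positive constants. The effect is nonlinear: for bounded periodic solutions of the Stokes equations with a fixed smooth force, $\varepsilon\to0$. In the language of \cite{PT25} we obtain the following.

\begin{cor}\label{cor:erg}
There are shift-invariant ergodic probability measures $\mu_n$ on smooth trajectories $(u,p,f)$ solving \eqref{eq:NS} with viscosity $\nu_n\to0$, with these properties. The law of $f$ under $\mu_n$ does not depend on $n$ and is compactly supported in $C^\infty$. Almost surely $\|u\|_{L^\infty}\le C$ and $u$ is not a steady state. For every $t$, the random field $u(t)$ has positive variance and
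\[
\nu_n\,\mathbb E^{\mu_n}\fint_{\T^3}|\nabla u(t)|^2\ge\frac1{100}.
\]
\end{cor}

\begin{oss}
The theorem concerns a sequence of viscosities and a force that depends on time and is not a trigonometric polynomial. We do not claim that the solutions are stable, nor that they converge strongly to an Euler flow. As usual for long-time averages, the initial data depend on $\nu$. We therefore answer the stationary counterpart of \cite[Question 2.1]{BDL23}, and not the finite-time question with a fixed datum.
\end{oss}

Our solutions are $2\frac12$-dimensional, so the vertical velocity is a passive scalar. It is stirred by \emph{unforced} Euler flows, namely rows of vortex dipoles that sweep through irrotational fluid. Their size is a negative power of $\log(1/\nu)$, so the force needed to sustain them against viscosity is small in every $C^k$. Each row displaces the fluid by a shear, which is the drift of Darwin \cite{Da53}. Long chains of rows move the scalar from scale one to the scale of the rows, and alternating rows carry it down to the diffusive scale.

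The main difficulty is that the force sustaining the rows at viscosity $\nu_n$ also acts at all other viscosities. We handle this by writing the horizontal force as the Euler operator applied to an auxiliary field $W$. This field is a uniform stream outside a set of thin strips, and it returns each particle to the position it would have had in the uniform stream. The rows for later viscosities are then placed between the strips. Matching $W$ exactly with the $n$-th solution is a control problem for two flows driven by one force.

Several ingredients have antecedents. Treating two flows with a common force as an underdetermined system appears in \cite{BHP23}, and travelling dipoles serve as building blocks in \cite{BCK24}. The local inverse in Section~\ref{ssec:abs} follows Gromov's principle for underdetermined operators \cite[\S2.3.8]{Gr86}, which was used in control theory in \cite{CL14}. The reduction to finitely many modes is the nudging of \cite{AOT14}. Desingularization of point vortices is classical, see \cite{CLW14} and, for periodic rows, \cite{Ga20,OW25}. Our chains resemble the balanced configurations of \cite{MT12}. The analysis of the scalar uses backward stochastic trajectories as in \cite{DE17}, and strong shears with random phases as in \cite{BXY17,BCZG23}. We prove the forms of these ideas that we need.

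Section~\ref{sec:prelim} states three iterative propositions and deduces the main results from them. Section~\ref{sec:rows} describes the vortex rows. Sections~\ref{sec:approx}, \ref{sec:control} and \ref{sec:scalar} contain the approximate solution, the exact controls and the estimates on the vertical velocity. The existence of the rows is proved in the Appendix.

\section{Preliminaries and main iterative propositions}\label{sec:prelim}

\subsection{Notation}
Horizontal points are $z=(x,y)$, identified with $x+iy$, and $\partial,\bar\partial$ are the complex derivatives. A set of values of $y$ is identified with the corresponding union of horizontal lines. We write $\nabla^\perp=(-\partial_y,\partial_x)$ and $\{\phi,\psi\}=\nabla^\perp\phi\cdot\nabla\psi$. For a divergence-free planar field $V$ we set
\begin{gather*}
\omega_V=\curl V,\qquad D_V=\partial_t+V\cdot\nabla,\qquad D=\partial_t+\partial_y,\qquad \cN_\nu(V)=D_V\omega_V-\nu\Delta\omega_V,\\
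L^\nu_V\psi=D_V\Delta\psi+\{\psi,\omega_V\}-\nu\Delta^2\psi,\qquad \cA_V\chi=L^0_VD_V\chi .
\end{gather*}
Thus $L_V^\nu$ is the linearization of $\cN_\nu$, acting on stream functions. Horizontal fields are smooth and $P$-periodic in time, where $P=2\pi/j_0$ and $j_0$ is a large even integer. The norms $C^k$ include time derivatives.

Let $\ell:=\log(1/\nu)$. We write $\phi\prec a$ if for every $k$ there is $C_k$ such that $\|\phi\|_{C^k}\le\ell^{C_k}a$ for all small $\nu$. A quantity is \emph{negligible} if it is $\prec\nu^j$ for every $j$. The constants $C_k$ and the meaning of ``small $\nu$'' may depend on the step $n$ of the iteration and on the order of approximation $M$ below. A constant is \emph{absolute} if it does not depend on $n$, $M$, $\nu$.

\subsection{Preparation of the scheme}
We work in a frame in which the fluid has mean velocity $e_2$. Fix $g_0\in C_c^\infty((3,4))$ with $g_0\ge0$ and $\int g_0=1$. Define $g$ on $\R\times\T^2$ by
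\[
g(t,x,y):=g_0(y)\cos x\,\cos\big(\pi(y-t)/P\big),\qquad 0\le y<2\pi,
\]
so that $g(t+P)=-g(t)$. We shall construct one field $W_\infty$ and a sequence of pairs $(V,\theta)$ on $\R\times\T^2$ solving
\begin{equation}\label{eq:system}
\cN_\nu(V)=\cN_0(W_\infty),\qquad D_V\theta-\nu\Delta\theta=g,
\end{equation}
where $V$ and $W_\infty$ have spatial mean $e_2$. Given $V$, the second equation has a unique $2P$-periodic solution of zero mean. By uniqueness it satisfies $\theta(t+P)=-\theta(t)$.

Given a function $\chi$, let $\Phi^\sigma_t$ be the flow at time $\sigma$ of $\nabla^\perp\chi(t,\cdot)$, and define
\[
\chi\star W:=W+\nabla^\perp\int_0^1(D_W\chi)\circ\Phi^{-\sigma}\,d\sigma .
\]
The trajectories of $\chi\star W$ are the images under $\Phi^1_t$ of those of $W$. Indeed, the field $W^\sigma$ obtained by transporting trajectories with $\Phi^\sigma_t$ satisfies $\partial_\sigma W^\sigma=\nabla^\perp D_{W^\sigma}\chi$, and $D_{W^\sigma}\chi=(D_W\chi)\circ\Phi^{-\sigma}$. For small $\chi$ it follows that
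\begin{equation}\label{eq:star}
\|\cN_0(\chi\star W)-\cN_0(W)-\cA_W\chi\|_{C^k}\le C\|\chi\|_{C^{k+8}}^2,
\end{equation}
where $C$ depends on finitely many derivatives of $W$.

\begin{defn}
Let $S\subset(-1,1)$ be a finite union of closed intervals. A field is \emph{$S$-admissible} if it is obtained from $e_2$ by finitely many operations $W\mapsto\chi\star W$ with $\chi$ supported in $S$.
\end{defn}

If $W$ is $S$-admissible, then $W-e_2$ has a stream function supported in $S$. Each trajectory of $W$ agrees, whenever it is outside $S$, with one fixed trajectory of $e_2$. In particular all trajectories on $\T^2$ close up after time $2\pi$.

\subsection{Induction scheme}
We use small absolute constants $c_0$, $r$ and $P$. The first is fixed in Lemma~\ref{lem:strip} and Section~\ref{sec:control}, the other two in Section~\ref{sec:scalar}. Put $r_n:=(2-2^{-n})r$. The inductive hypothesis is as follows.

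\smallskip
\noindent$(\mathrm H_n)$\quad We are given a finite union of closed intervals $S_n\subset[-r_n,r_n]$ with $|S_n|\le(1-2^{-n})r$, and a family $\mathfrak W_n$ of $S_n$-admissible fields, compact in $C^\infty$, on which $\|W-e_2\|_{C^2}\le(1-2^{-n})c_0$.
\smallskip

We start from $S_0=\emptyset$ and $\mathfrak W_0=\{e_2\}$. In the next three propositions we assume $(\mathrm H_{n-1})$, fix $M\in\N$, put $r':=(r_{n-1}+r_n)/2$, and take $\nu$ small. All bounds are uniform in $W\in\mathfrak W_{n-1}$. All constructed functions depend continuously on $W$ in $C^\infty$, and the constructed sets do not depend on $W$.

\begin{prop}\label{prop:approx}
There are a set $S'$ with $S_{n-1}\subset S'\subset[-r',r']$ and $|S'\setminus S_{n-1}|\le2^{-n-1}r$, and fields $V^a,W^a$, such that:
\begin{enumerate}
\item $W^a$ is $S'$-admissible and $W^a-W\prec\nu$;
\item $V^a$ has mean $e_2$ and equals $e_2$ for $r'\le|y|\le\pi$. Moreover $V^a\prec1$, and $|V^a|\le C_*$ with $C_*$ absolute;
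\item $\cN_\nu(V^a)-\cN_0(W^a)\prec\nu^{2M+1}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:scalar}
The field $V^a$ can be chosen so that the solution of $D_{V^a}\theta^a-\nu\Delta\theta^a=g$ satisfies
\[
\|\theta^a\|_{L^\infty}\le6\|g_0\|_{L^\infty},\qquad\langle g\theta^a\rangle\ge1/60 .
\]
\end{prop}

Let $H^s$ be the Sobolev space on $(\R/P\Z)\times\T^2$ of functions with zero spatial mean at each time. Let $\Pi$ be the projection onto space-time frequencies of size at most $\nu^{-5}$, and let $E$ be its range. Put
\[
L:=L^\nu_{V^a}\Delta^{-1},\qquad\tilde L:=L+\nu^{-10}\Pi,\qquad\cA:=\cA_{W^a}.
\]

\begin{prop}\label{prop:control}
The operator $\tilde L$ is invertible, and $\|\nabla\tilde L^{-1}\varrho\|_{H^2}\le\|\varrho\|_{H^2}$. There are a set $S_n\supset S'$ as in $(\mathrm H_n)$ and a linear map $E\ni e\mapsto(\omega^e,\chi^e)$, with $\chi^e$ supported in $S_n$, such that
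\[
\|\omega^e\|_{C^k}+\|\chi^e\|_{C^k}\le\nu^{-\kappa_k}\|e\|_{L^2}\qquad\text{for each $k$ and small $\nu$},
\]
and such that $\mathcal Ee:=e+\cA\chi^e-L\omega^e$ satisfies
\begin{equation}\label{eq:half}
\|\nu^{-10}\Pi\tilde L^{-1}\mathcal Ee\|_{L^2}\le\tfrac12\|e\|_{L^2}.
\end{equation}
The exponents $20\le\kappa_0\le\kappa_1\le\dots$ are absolute.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: A family of forces.}
At step $n$ apply the propositions with $M=M_n:=10\kappa_{n+10}$ and a small $\nu=\nu_n$. Let $B_n:=\{e\in E:\|e\|_{L^2}\le\nu_n^{M_n}\}$. For $W_{n-1}\in\mathfrak W_{n-1}$ and $e_n\in B_n$ define
\[
W_n:=\chi^{e_n}\star W^a .
\]
These fields form a compact family $\mathfrak W_n$, and $\|W_n-W_{n-1}\|_{C^{n+4}}\le\nu_n^{1/2}$. With $\nu_0:=1$ and $M_0:=0$, we take $\nu_n$ in the given sequence and so small that
\begin{equation}\label{eq:tail}
\nu_n^{1/2}\le2^{-n}c_0\,\nu_{n-1}^{2M_{n-1}+1}.
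\end{equation}
Then $(\mathrm H_n)$ holds. For each $\mathbf e=(e_n)\in\mathbf B:=\prod_nB_n$, the fields $W_n$ converge in $C^\infty$ to a field $W_\infty(\mathbf e)$. It depends continuously on $\mathbf e$ in the product topology.

\emph{Step 2: Reduction to finitely many modes.}
Fix $n$ and $\mathbf e$, drop the index $n$, and put $\kappa:=\kappa_{10}$. By Proposition~\ref{prop:approx}(3), \eqref{eq:star} and \eqref{eq:tail},
\[
R:=\cN_0(W_\infty)-\cN_\nu(V^a)-\cA\chi^e\quad\text{satisfies}\quad\|R\|_{H^2}\le\nu^{2M-3\kappa}.
\]
Also $\|\mathcal Ee\|_{H^2}+\|\nabla\omega^e\|_{H^2}\le\nu^{M-2\kappa}$. Since $H^2$ is an algebra, $Q(\omega):=\{\Delta^{-1}\omega,\omega\}$ satisfies $\|Q(\omega)\|_{H^2}\le C\|\nabla\omega\|_{H^2}^2$, with the corresponding Lipschitz bound. The contraction principle therefore gives a unique solution of
\[
\varrho=\mathcal Ee+R-Q(\omega),\qquad\omega:=\omega^e+\tilde L^{-1}\varrho,
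\]
in the ball $\|\varrho\|_{H^2}\le2\nu^{M-2\kappa}$. It is continuous in $\mathbf e$, and $\|\varrho-\mathcal Ee\|_{H^2}\le C\nu^{2M-4\kappa}$. By \eqref{eq:half},
\[
T_n(\mathbf e):=\nu^{-10}\Pi\tilde L^{-1}\varrho\in B_n .
\]
For $V:=V^a+\nabla^\perp\Delta^{-1}\omega$ we have $L\omega=\cA\chi^e+e-\mathcal Ee+\varrho-T_n(\mathbf e)$, and hence
\[
\cN_\nu(V)-\cN_0(W_\infty)=e_n-T_n(\mathbf e).
\]

\emph{Step 3: The fixed point.}
The map $(T_n)_n$ is continuous from the compact convex set $\mathbf B$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. For this $\mathbf e$, the first equation of \eqref{eq:system} holds for every $n$ with the same $W_\infty$. Each $V$ is smooth by parabolic regularity, and $\|V-V^a\|_{L^\infty}\le\nu^{10}$.

\emph{Step 4: Conclusion.}
Let $\theta$ solve the second equation of \eqref{eq:system}. On periodic functions of zero mean, the inverse of $D_V-\nu\Delta$ has norm at most $C/\nu$ in $L^\infty$. This follows from the maximum principle, the energy estimate and Nash's $L^2\to L^\infty$ bound \cite{Na58}, none of which depends on the divergence-free drift. Parabolic regularity at scale $\nu$ gives $|\nabla\theta^a|\le C/\nu$. Hence $\|\theta-\theta^a\|_{L^\infty}\le C\nu^{8}$, and
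\[
\nu\langle|\nabla\theta|^2\rangle=\langle g\theta\rangle\ge1/100 .
\]
Let $F$ be the Leray projection of $D_{W_\infty}W_\infty$. It has zero mean and curl $\cN_0(W_\infty)$. The fields
\[
u_n:=(V-e_2,\theta)(t,x,y+t),\qquad f:=(F,g)(t,x,y+t),
\]
extended independently of the third coordinate, solve \eqref{eq:NS} and have all the stated properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erg}]
Let $\mu_n$ be the law of $(u_n,p_n,f)(\cdot+s)$ with $s$ uniform in $[0,2\pi)$. It is the invariant measure of a periodic orbit of the shift, hence ergodic, and expectations are time averages. The force $f$ depends on time, so $u_n$ is not steady. Therefore $u(t)$ has positive variance.
\end{proof}

\section{Construction of the vortex rows}\label{sec:rows}

A \emph{profile of slope $a$} is a smooth solution of $\{\Psi,\Delta\Psi\}=0$ on $\T\times\R$ with two properties. First, $\Psi-x-ay$ is single-valued and converges exponentially to constants as $y\to\pm\infty$. Second, $\Delta\Psi$ is compactly supported inside finitely many disjoint discs bounded by streamlines, called \emph{cores}. Let $H:=(0,\pi)\times\R$. The next two statements are proved in the Appendix.

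\begin{prop}\label{prop:rows}
There is a profile of slope $1$. For every $N\ge0$ there is a profile $\Psi_N$ of slope $0$, odd in $x$, with $2N+1$ cores in $H$. The following properties hold uniformly in $N$.
\begin{enumerate}
\item[(a)] The function $\Psi_N-x$ and its derivatives are bounded and decay exponentially away from the cores. The vertical distances between consecutive cores are bounded above and below. At both ends of the cylinder, the coefficient of $e^{-|y|}\sin x$ in $\Psi_0-x$ is not zero.
\item[(b)] For $\delta>0$, the set $H\cap\{\delta\le\Psi_N\le\pi-\delta\}$ does not meet the cores, and $|\nabla\Psi_N|\ge c(\delta)>0$ on it. There are $N+1$ disjoint horizontal bands of fixed height on which $|\nabla^2\Psi_N|\ge c$.
\item[(c)] In the $j$-th core, $\Delta\Psi_N=F_j(\Psi_N)$. The core contains a closed annulus $A_j$ with the same outer boundary, foliated by streamlines that are $C^2$-close to concentric circles. The vorticity vanishes near the outer boundary of $A_j$, and it is a nonzero constant near and inside the inner boundary.
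\item[(d)] Each core lies in its own component of $H\cap\{\Psi_N<0\}$ or $H\cap\{\Psi_N>\pi\}$. The boundary of this component contains a segment of $\partial H$ joining two consecutive simple stagnation points. Moreover $\partial_y\Psi_N\ne0$ on the closed vertical segment that runs, above the centre of the core, from the inner boundary of $A_j$ to the boundary of the component.
\end{enumerate}
\end{prop}

We call the profile of slope $1$ the \emph{oblique row}, $\Psi_0$ the \emph{straight row}, and $\Psi_N$ a \emph{chain}.

\begin{lemma}\label{lem:lin}
Let $G$ be supported in $\bigcup A_j$, with $\int_HG\,\partial_y\Psi_N=0$. There are constants $c_j$ and a function $\zeta$ supported in $\bigcup A_j$, with $\int_{A_j}\zeta=0$, such that
\[
\zeta=F_j'(\Psi_N)(\psi-c_j)+G\quad\text{in }A_j,
\]
where $\psi$ is the decaying solution of $\Delta\psi=\zeta$ in $H$ that vanishes on $\partial H$. The map $G\mapsto\zeta$ is linear, and $\|\zeta\|_{C^k}\le C_k(N+1)^3\|G\|_{C^k}$.
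\end{lemma}

Label an incoming streamline by the limit $s$ of $x+ay$ at $y=-\infty$. A label is \emph{singular} if $\Psi$ takes the same value on its streamline as at a stagnation point outside the cores. There are finitely many singular labels modulo $2\pi$. For chains we take them to be $0$ and $\pi$. A streamline with any other label avoids the cores and runs to $y=+\infty$. Along it $x+ay$ changes by a constant independent of $s$. We define the \emph{delay} $\tau(s)$ as the total increment of $t-y$ along the streamline.

\begin{lemma}\label{lem:delay}
At non-singular labels, $\tau''\ge c(N+1)$, where $N=0$ for the two rows. At distance at least $\delta$ from the singular labels, the speed is at least $1/C(\delta)$ and
\[
|\tau|+|\tau'|+|\tau''|\le C(\delta)(N+1).
\]
For the two rows one can take $C(\delta)=C\delta^{-C}$.
\end{lemma}

\begin{proof}
The bound on the speed is Proposition~\ref{prop:rows}(b) for chains. For rows it holds because the conjugate velocity $h:=v_1-iv_2$ is holomorphic outside the cores, so that its zeros have finite order. Each streamline in question therefore has a tubular neighbourhood of controlled width, and its length between the ends of the profile is at most $C(\delta)(N+1)$. The upper bounds follow from the identity
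\[
\frac d{ds}\int_{\Psi=s}\phi\,\frac{dl}{|\nabla\Psi|}=\int_{\Psi=s}\dvg\Big(\phi\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big)\frac{dl}{|\nabla\Psi|}
\]
and the exponential decay at infinity.

Near the streamline, use the complex potential $w=\varphi-i\Psi$ as a coordinate, so that $dz/dw=1/h$ and $dt=|dz/dw|^2d\varphi$. Since $\Delta_w|dz/dw|^2=4|d^2z/dw^2|^2$ and $\varphi$-derivatives integrate to zero,
\[
\tau''=4\int\Big|\frac{d^2z}{dw^2}\Big|^2d\varphi=4\int\frac{|h'|^2}{|h|^4}\,dt .
\]
The speed is bounded above, and the streamline crosses $N+1$ bands of fixed height on which $|h'|\ge c$.
\end{proof}

\section{Construction of the approximate solution}\label{sec:approx}

Let $A_1\ll A_2$ be large absolute constants, fixed in Section~\ref{sec:scalar}, and set
\[
K:=\lceil\ell^{A_1}\rceil,\qquad d^{-1}:=j_0\lceil\ell^{A_2}\rceil .
\]
A profile of slope $a\in\{0,\pm1\}$ is placed at scale $d$, height $y_0$ and phase $x_0$ by forming the Euler flow
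\[
ae_1+(\nabla^\perp\Psi)\big((x-at-x_0)/d,\,(y-y_0)/d\big).
\]
This flow is $P$-periodic and tends to $e_2$ away from the cores. We cut off $\Psi-x-ay$ to its limiting constants at distance about $\ell^2$ from the cores, which produces a negligible error. A row then occupies a strip of height $O(d\ell^2)$ and equals $e_2$ outside it, so rows in disjoint strips can be superposed. By \emph{cell units} we mean that space and time are divided by $d$. Changing units does not affect the relation $\prec$.

\subsection{Correction of the chains}
The chains will fill a fixed proportion of the torus, so their corrections must be confined to a small set of heights.

\begin{lemma}\label{lem:slit}
For $\beta>0$ there is a finite union of intervals $\Sigma_N$, with $|\Sigma_N|\le\beta(N+1)$, for which the following holds. Let $R$ be supported in $\bigcup A_j$, with $\int_{A_j}R=0$ for all $j$ and $\int_HxR=0$. Then there are $\psi$ as in Lemma~\ref{lem:lin} and $\chi$ supported in $\Sigma_N\cap\bigcup A_j$ such that
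\[
L^0_{\nabla^\perp\Psi_N}\psi-\partial_y^2\Delta\chi=R,\qquad\|\psi\|_{C^k}+\|\chi\|_{C^k}\le C_{k,\beta}(N+1)^3\|R\|_{C^{k+4}} .
\]
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_N$ and fix an annulus $A=A_j$. By symmetry we may assume that $\Psi<0$ there.

\emph{Step 1: If $\partial_y^2\Delta[\varphi(\Psi)]=0$ in $A$, then $\varphi$ is constant.}
Put $\mathsf u:=\Delta[\varphi(\Psi)]$. Near the outer boundary of $A$ we have $\mathsf u=\varphi''(\Psi)|\nabla\Psi|^2$. On the vertical segment in Proposition~\ref{prop:rows}(d), the equation $\partial_y^2\mathsf u=0$ is a nonsingular linear ODE for $\varphi''$, with analytic coefficients where the flow is irrotational. So the restriction of $\varphi''$ to the outer values of $\Psi$ extends to an analytic function $\mathsf g$ defined up to and across the value $0$. By analytic continuation, $\partial_y^2[\mathsf g(\Psi)|\nabla\Psi|^2]=0$ near the segment of $\{x=0\}$ given by (d).

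Suppose $\mathsf g\not\equiv0$, and let $k$ be its order of vanishing at $0$. The coefficient of $x^k$ shows that $(\partial_x\Psi(0,y))^{k+2}$ is affine in $y$ on the segment. It vanishes at both ends but not identically, which is impossible. Hence $\mathsf u=0$ near the outer boundary. Since $\mathsf u$ is affine on vertical segments, $\mathsf u=0$ in all of $A$.

Now $\varphi(\Psi)$ is harmonic in $A$. If it is not constant, its flux through the streamlines is nonzero, and $\varphi'$ never vanishes. Near the inner boundary, $\varphi''|\nabla\Psi|^2=-\varphi'\Delta\Psi\ne0$ shows that $|\nabla\Psi|$ is a function of $\Psi$, and so is $\Delta\Psi$. The streamlines there are then parallel curves of constant curvature, that is, concentric circles. By analyticity $\varphi(\Psi)$ is radial in $A$, and then $\Psi$ is radial in the surrounding irrotational region. This contradicts $\Psi=0$ on a segment.

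\emph{Step 2: Averages over streamlines.}
Put $\overline R(s):=\oint_{\Psi=s}R\,|\nabla\Psi|^{-1}dl$. We seek $\chi$ with $\overline{R+\partial_y^2\Delta\chi}=0$. Take a very thin horizontal strip, at half the inner radius of $A$ above the centre. Its right half crosses every streamline of $A$ transversally, and $\partial_y\Psi\ne0$ there. Let $b(y)\ge0$ be a bump function in this strip. For $\chi=b(y)\Theta(\Psi)$, restricted to the right half,
\[
\overline{\partial_y^2\Delta\chi}=\mathcal L\Theta,
\]
where $\mathcal L$ is a fourth-order ordinary differential operator whose leading coefficient $\oint b\,(\partial_y\Psi)^2|\nabla\Psi|\,dl$ is positive. By integrating from the inner boundary, we can solve $\mathcal L\Theta=\mathsf m$ with support in $A$ whenever $\mathsf m$ is orthogonal to the four-dimensional space $\ker\mathcal L^*$. This space contains the constants.

By Step 1 there are $\chi^{(1)},\chi^{(2)},\chi^{(3)}\in C_c^\infty(A)$ such that the pairing $\int\varphi(\Psi)\,\partial_y^2\Delta\chi^{(i)}$ with $\varphi\in\ker\mathcal L^*/\R$ is nondegenerate. Multiply them by a rapidly oscillating periodic function of $y$ with mean one, supported on a small fraction of each period. The products converge weakly to the $\chi^{(i)}$ as the period tends to zero, so the pairing remains nondegenerate. A combination of these three functions gives the required orthogonality, because $\int R=0$. This produces $\chi$, supported in a set of heights of measure at most $\beta/2$.

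The translates of $\Psi_N$ near its cores form a precompact family in $C^\infty$, and its limit points still satisfy (c) and (d). The choices made for one member work for all nearby members. A finite covering gives bounds independent of $j$ and $N$.

\emph{Step 3: Conclusion.}
Integrating along the closed streamlines, we solve $\{\Psi,G\}=R+\partial_y^2\Delta\chi$ with $G$ supported in the annuli. Then $\int G\,\partial_y\Psi=\int x\{\Psi,G\}=0$. Lemma~\ref{lem:lin} gives $\psi$ with
\[
L^0_{\nabla^\perp\Psi}\psi=\{\Psi,\zeta-F_j'(\Psi)\psi\}=\{\Psi,G\}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:chain}
Let $V^0$ be a chain at scale $d$ with $N\le C/d$. There are steady fields $V,W'$ with $V-V^0\prec\nu$, $W'-e_2\prec\nu$ and $\cN_\nu(V)-\cN_0(W')\prec\nu^{2M+1}$. The field $V-V^0$ has a stream function supported in the strip of the chain, and $W'$ is admissible for the rescaled set $\Sigma_N$.
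\end{cor}

\begin{proof}
Work in cell units, with stream functions odd in $x$, and postpone the cutoff. Start from $(V^0,e_2)$. The residual $R=\cN_\nu(V)-\cN_0(W')$ is supported in the annuli and has zero integral on each of them. It also satisfies $\int_HxR=0$. Indeed, $\int x\{\Psi,\omega\}=\int\omega\,\partial_y\Psi=0$ whenever $\omega$ is compactly supported and $\Psi-x$ is its Dirichlet potential, and $\int x\Delta\omega=0$.

Suppose $R\prec\nu^j$. Replace $(V,W')$ by $(V-\nabla^\perp\psi,(-\chi)\star W')$, with $\psi,\chi$ from Lemma~\ref{lem:slit}. The new residual has the same structure, and it is $\prec\nu^{j+1}$ by \eqref{eq:star}. After finitely many iterations, cut off the exponential tails.
\end{proof}

\subsection{Absorbers}\label{ssec:abs}
Viscosity also acts on the perturbations of $W$ inherited from earlier steps. The resulting wakes and pressure tails must not reach the chains. We remove them with a fixed arrangement of straight rows, which we call an \emph{absorber}.

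\begin{lemma}\label{lem:abs}
There is a superposition $V^0$ of a fixed number of straight rows, with scales $d$, $d/2$, $d/3$ and fixed phases in cell units, which occupies a strip of height $O(d\ell^2)$. There is also a closed band $U$ of height $d$ above all its cores, such that the following holds. Let $R\prec a\le1$ be supported in $U$, and assume that
\begin{equation}\label{eq:mom}
\int R\,dx\,dy=\int yR\,dx\,dy=0\qquad\text{at every time}.
\end{equation}
Then there are $\psi,\chi\prec a$, linear in $R$ and supported in the part of the strip not above $U$, such that
\[
L^0_{V^0}\psi-D^2\Delta\chi=R+\text{negligible},
\]
and $V^0$ is irrotational on the support of $\psi$. The same statement holds with ``above'' replaced by ``below''.
\end{lemma}

\begin{proof}
We use cell units and treat the first case; the second is symmetric. In a band at a large fixed distance above a straight row, $V^0=e_2+Z$ with $h:=Z_1-iZ_2$ holomorphic. By Proposition~\ref{prop:rows}(a), $h=\mathrm{const}\cdot e^{iz}(1+O(e^{-y}))$ with a nonzero constant, so $h'\ne0$ in the band. Let $U$ be such a band for the top row.

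For real $\psi$ we have $Z\cdot\nabla\psi=2\re(h\bar\partial\psi)$, and therefore
\[
L^0_{V^0}\psi=D_{V^0}\Delta\psi=\Delta D_{V^0}\psi-8\re\bar\partial^2(h'\psi).
\]
Since $\partial\overline{h'}=0$, it follows that for every complex function $w$,
\begin{equation}\label{eq:key}
L^0_{V^0}\psi=\re\bar\partial^2T+\Delta\Big[D_{V^0}\psi-\re\bar\partial\big(w/\overline{h'}\big)\Big],\qquad\text{where }\ \overline{h'}\,T=-8|h'|^2\psi+4\partial w .
\end{equation}

\emph{Step 1: Reduction to a Laplacian.}
Let $\zeta$ be the decaying stream function of $Z$ in $U$. We first arrange that $\int\zeta R=0$ at each time. Put the top row at the origin and let $\chi_0:=\rho(y)e^y\sin x$. Here $\rho$ equals $1$ from height $-\ell^2/2$ up to $U$, drops to $0$ inside $U$, and vanishes below $-\ell^2$. Then $\Delta\chi_0$ is supported in $U$ up to a negligible term. For a function $c(t)$,
\[
\int_U\zeta\,D^2\Delta(c\chi_0)=\mathrm{const}\cdot(\partial_t+1)^2c,
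\]
with a nonzero constant, because $\int_Ue^{-y}(\partial_y^2-1)(\rho e^y)\,dy=-2$. The operator $\partial_t+1$ is invertible on periodic functions. So adding a suitable $D^2\Delta(c\chi_0)$ to $R$ gives the condition, and it preserves \eqref{eq:mom}.

Next write $R=\re\bar\partial^2T$ with $T$ supported in $U$. For the mean in $x$, integrate twice in $y$ and use \eqref{eq:mom}. For the other modes, take $\re T=4\partial_x^{-2}R$ and $\im T=-\frac12\partial_x^{-1}\partial_y\re T$. Since $\overline{h'}=2i\bar\partial^2\zeta$, we have $\int\im(\overline{h'}T)=2\int\zeta R=0$. Hence the divergence equation $4\im\partial w=\im(\overline{h'}T)$ has a solution supported in $U$. The second relation in \eqref{eq:key} now defines a real $\psi$, and
\[
L^0_{V^0}\psi=R+\Delta\Xi,\qquad\operatorname{supp}\Xi\subset U,\qquad\int\Xi\,dt\,dx\,dy=0 .
\]
It remains to modify $\psi$ so that $\Xi=D^2\chi$ with $\chi$ compactly supported in $y$. This holds exactly when the two moments
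\[
\mathsf m_k[\Xi](x,s):=\int y^k\,\Xi(y-s,x,y)\,dy,\qquad k=0,1,
\]
vanish. In that case $\chi$ is supported in the smallest strip containing the support of $\Xi$.

\emph{Step 2: The moment $\mathsf m_0$.}
Let $\vartheta$ be real and supported in a band as above, over any row. Take $w=\bar\partial\vartheta$ and $\psi=\Delta\vartheta/(8|h'|^2)$ in \eqref{eq:key}. Then $T=0$, so this choice changes $\Xi$ by
\[
\mathcal Q\vartheta:=D_{V^0}\frac{\Delta\vartheta}{8|h'|^2}-\re\bar\partial\big(\bar\partial\vartheta/\overline{h'}\big).
\]
For $\phi=\phi(x,y-t)$ the adjoint is
\[
\mathcal Q^*\phi=-\Delta\frac{Z\cdot\nabla\phi}{8|h'|^2}-\re\bar\partial\big(\bar\partial\phi/\overline{h'}\big)=:\sum_{1\le|\alpha|\le3}c_\alpha(z)\,\partial^\alpha\phi ,
\]
where $\partial^\alpha$ denotes derivatives in $x$ and $y$. Its first-order part is
\[
-\re\Big[\big(1+(h/h')'\big)\,\overline{(1/h')'}\;\bar\partial\phi\Big].
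\]
As $x$ varies in the band, the coefficient in brackets winds around the origin. So the first-order parts of the vectors $c(z)=(c_\alpha(z))\in\R^9$ span $\R^2$. For a row of scale $1/\lambda$, the coefficients become $\lambda^{1-|\alpha|}c_\alpha(\lambda z)$. Let $\mathcal S\subset\R^9$ be the span of all these vectors for $\lambda=1,2,3$. By the Vandermonde determinant, $\mathcal S$ contains the two unit vectors $\mathbf e_1,\mathbf e_2$ corresponding to $\partial_x\phi$ and $\partial_y\phi$.

Choose a basis of $\mathcal S$ among these vectors. Given $x_0$, stack finitely many rows, with phases chosen so that the basis vectors are attained at points of the line $x=x_0$. Their averages in $y$ over short intervals still form a basis of $\mathcal S$, and they do so for all $x$ near $x_0$. Finitely many such stacks and a partition of unity in $x$ give smooth functions $b^1,b^2$, supported in the bands and $2\pi$-periodic in $x$, with $\int b^kc\,dy=\mathbf e_k$.

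For $\vartheta=-\sum_kb^k(x,y)\,q_k(x,y-t)$, duality gives $\mathsf m_0[\mathcal Q\vartheta]=\partial_xq_1+\partial_sq_2$. So we can produce any moment $\mathsf m_0$ of zero mean, and in particular we can cancel $\mathsf m_0[\Xi]$.

\emph{Step 3: The moment $\mathsf m_1$.}
Place a second copy of these stacks a distance $Y\approx C\ell^2$ below the first, and consider $\vartheta(t,x,y)-\vartheta(t+Y,x,y+Y)$. This leaves $\mathsf m_0$ unchanged and changes $\mathsf m_1$ by $Y\mathsf m_0[\mathcal Q\vartheta]$. We can therefore make $\mathsf m_1$ constant. Finally, take $\psi=\psi(y)$ supported in a gap where $V^0=e_2$. It changes $\Xi$ by $\psi'$, which leaves $\mathsf m_0$ unchanged and changes $\mathsf m_1$ by $-\int\psi$. This removes the constant.

Every operation above is linear, loses a fixed number of derivatives, and costs at most a power of $\ell$.
\end{proof}

\begin{lemma}\label{lem:strip}
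Let $\Sigma\subset(-1,1)$ be a strip with an absorber at each end, the bands $U_\pm$ facing outwards. Between the absorbers, let $\Sigma$ contain either one component of $S_{n-1}$ or a stack of at most $\ell^C$ rows. Let $V^0$ be the superposition in $\Sigma$ of $W$ and all these rows. Then there are $V$ and a $\Sigma$-admissible $W'$ such that, in $\Sigma$,
\[
V-V^0\prec\nu,\qquad W'-W\prec\nu,\qquad\cN_\nu(V)-\cN_0(W')\prec\nu^{2M+1}.
\]
The field $V-V^0$ has a stream function supported in the absorbers.
\end{lemma}

\begin{proof}
Extend the fields by $e_2$ to the cylinder. We start from $(V^0,W)$, whose residual is $\prec\nu$, and iterate as in Corollary~\ref{cor:chain}. Up to negligible terms, each residual $R$ is supported between the outer edges of $U_\pm$. It satisfies \eqref{eq:mom}, because the integrals over $\Sigma$ of the first components of $V$ and $W'$ are constant in time. It therefore suffices, given such an $R\prec a$, to solve
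\[
L^0_{V^0}\psi-\cA_W\chi=R+\text{negligible},\qquad\psi,\chi\prec a,
\]
with $\psi$ supported in the absorbers and both functions supported between the outer edges of $U_\pm$.

Let $D_W^{-1}$ denote integration along trajectories from $y=-\infty$. Let $\mathcal G$ be the inverse Laplacian with kernel $-e^{-|k||y-y'|}/2|k|$ on the modes $k\ne0$ in $x$, and with kernel $(y-y')_+$ on the mean. Let $\rho(y)$ be a fixed cutoff equal to $1$ on $[-1,1]$. If $c_0$ is small, the equation
\[
\omega=-D_W^{-1}\big(R+\{\mathcal G(\rho\omega),\omega_W\}\big)
\]
is solved by contraction in $L^\infty$. Since $\nabla\mathcal G$ gains regularity in space, bootstrapping bounds all spatial derivatives of $\omega$. The equation then bounds its time derivatives, so $\omega\prec a$.

Put $\chi_1:=D_W^{-1}(\rho\,\mathcal G(\rho\omega))$. Then $\cA_W\chi_1=-R$ for $|y|\le1$. The mean of $\chi_1$ in $x$ vanishes below the supports of $R$ and $W-e_2$. Let $\rho_1(y)$ equal $1$ between $U_-$ and $U_+$ and drop to $0$ inside them. Then
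\[
R+\cA_W(\rho_1\chi_1)=R_-+R_+,\qquad\operatorname{supp}R_\pm\subset U_\pm .
\]
The mean of $R_-$ in $x$ is $D^2\partial_y^2$ applied to a function supported in $U_-$, so $R_-$ satisfies \eqref{eq:mom}. Both $R$ and $\cA_W(\rho_1\chi_1)$ satisfy \eqref{eq:mom}, so $R_+$ does too. In the absorbers $W=e_2$ and $\cA_W=D^2\Delta$. Applying Lemma~\ref{lem:abs} to $R_\pm$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}\label{ssec:layout}
Set
\[
m:=2\lceil\ell\rceil,\qquad j_*:=m^3+m+1,\qquad J:=j_*+m .
\]
For $1\le j\le J$ with $j\ne j_*$, \emph{stage $j$} is a stack of $K$ rows of scale $d$. The rows are straight if $j-j_*$ is even and oblique otherwise. Their phases are adjusted so that a particle meets all $K$ rows with the same label. Each of the stages $1,\dots,m^3$ may in addition be translated in $x$ as a whole. These translations are chosen in Lemma~\ref{lem:phase}.

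From top to bottom, we place the following objects.
\begin{enumerate}
\item In $(r_{n-1},r')$, at a fixed distance from its endpoints: an absorber; one mirror image in $x$ of every oblique row used; the stages $1,\dots,j_*-1$; an absorber.
\item An absorber on each side of every component of $S_{n-1}$. In every component of $[-r_{n-1},r_{n-1}]\setminus S_{n-1}$, a chain of scale $d$ and phase $0$ that fills its middle half.
\item In $(-r',-r_{n-1})$, at a fixed distance from its endpoints: an absorber; the stages $j_*+1,\dots,J$; an absorber.
\end{enumerate}
Everything between stages $j_*-1$ and $j_*+1$ is called stage $j_*$. The last absorber is counted as part of stage $J$. Just above each stage we leave a band of height $10d$ on which the velocity is $e_2$. The middle line of the band above stage $j$ is \emph{section $j$}.

The items (1) and (3) have height $O(JKd\ell^2)=o(1)$, provided $A_2$ is large compared with $A_1$. Since $|S_{n-1}|\le r$, the lengths of the chains satisfy
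\begin{equation}\label{eq:length}
c\,r/d\le\textstyle\sum(N+1)\le C\,r/d
\end{equation}
with absolute constants.

Let $V^0$ be the superposition of $W$ and all these objects. Apply Corollary~\ref{cor:chain} to each chain. Apply Lemma~\ref{lem:strip} to (1), to (3) and to each component of $S_{n-1}$. The corrections lie in disjoint strips, and together they define $V^a$ and $W^a$. Let $S'$ be the union of the strips used in Lemma~\ref{lem:strip} and the rescaled sets $\Sigma_N$. Then $|S'\setminus S_{n-1}|\le C\beta r+o(1)$, and we choose $\beta$ small depending on $n$.

The mirror images cancel the horizontal momentum of the oblique rows, so $V^a$ has mean $e_2$. The bound $|V^a|\le C_*$ holds because the profiles are uniformly bounded and occupy disjoint strips. All corrections depend continuously on $W$. \qed

\section{Construction of the exact controls}\label{sec:control}

We prove Proposition~\ref{prop:control}. In this section $W$ stands for $W^a$. Its derivatives of each order are bounded as $\nu\to0$.

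\subsection{Proof of Proposition~\ref{prop:control}: the operator $\tilde L$}
At time frequency $k_0$ and space frequency $k\ne0$, the symbol of $\partial_t-\nu\Delta+\nu^{-10}\Pi$ has modulus at least $\nu^{-10}$ on $E$, and at least $c\nu(|k_0|+|k|^2)$ elsewhere. Hence the inverse of this operator, followed by $\nabla$, has norm $O(\nu^{3/2})$ on every $H^s$. The remaining terms of $\tilde L$ are bounded in $H^s$ by $\ell^{C_s}\|\nabla\omega\|_{H^s}$. A Neumann series gives
\begin{equation}\label{eq:Ltilde}
\|\nabla\tilde L^{-1}\varrho\|_{H^s}\le\|\varrho\|_{H^s},\qquad s\in\{-5,2\}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:control}: unrestricted controls}
Given $e\in E$, we solve
\begin{equation}\label{eq:two}
L^\nu_{V^a}\psi-\cA\chi=e .
\end{equation}
The trajectories of $W$ are closed. Let $[\phi]$ denote the average of $\phi$ over them, viewed as a function of $(x,y-t)$ in the region where $W=e_2$. If $[\phi]=0$, the equation $D_W\omega=\phi$ has a unique solution with $[\omega]=0$. We denote it by $D_W^{-1}\phi$. It is given by an integral along trajectories over a time $2\pi$. Both $[\,\cdot\,]$ and $D_W^{-1}$ are bounded on $L^2$ with absolute norms, and they are bounded on $L^2_tH^s_x$ for every $s\ge0$.

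Fix $\rho\in C_c^\infty((2,3))$ with mean one on $\T$. On its support, $V^a=W=e_2$. For $a=a(x,y-t)$ of zero mean, put
\[
\mathcal Ca:=\Delta^2(\rho\,\Delta^{-2}a).
\]
This operator is bounded on every Sobolev space, and $[\mathcal Ca]=a$.

\emph{Step 1.} If $c_0$ is small, the system
\[
\omega=D_W^{-1}(\phi-\mathcal C[\phi]),\qquad\phi=-e-\{\Delta^{-1}\omega,\omega_W\},
\]
is solved by contraction in $L^2$. Here $\omega$ has zero spatial mean, because that mean is constant in time and $[\omega]=0$. The function $\phi+e$ has one more spatial derivative than $\omega$. Bootstrapping therefore bounds all spatial derivatives, and the equation bounds the time derivatives.

Put $\psi:=\nu^{-1}\rho\,\Delta^{-2}[\phi]$ and $\psi_1:=\psi+\Delta^{-1}\omega$. On the support of $\psi$ we have $L^\nu_{V^a}=L^0_W-\nu\Delta^2$. Hence
\[
L^\nu_{V^a}\psi-L^0_W\psi_1=-\mathcal C[\phi]-L^0_W\Delta^{-1}\omega=e .
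\]

\emph{Step 2.} Let $\alpha$ be supported where $V^a=W=e_2$. Adding $(D\alpha,(D-\nu\Delta)\alpha)$ to $(\psi,\psi_1)$ preserves the last equation, since the operators there have constant coefficients. For $\alpha=\rho\,a(x,y-t)$, this changes $[\psi_1]$ by $-\nu\Delta a$. Adding also a constant, we can arrange that $[\psi_1]=0$. Then $\chi:=D_W^{-1}\psi_1$ solves \eqref{eq:two}.

\emph{Step 3.} In the same way, \eqref{eq:two} is preserved when $(D^2\alpha,(D-\nu\Delta)\alpha)$ is subtracted from $(\psi,\chi)$. Normalize $\chi$ to have zero space-time mean, and take $\alpha=\rho_1(D-\nu\Delta)^{-1}\chi$. Here $\rho_1(y)$ vanishes for $|y|\le r'$ and equals $1$ for $r_n\le|y|\le\pi$. The new $\chi$ is supported in $|y|\le r_n$.

Each step loses a fixed number of derivatives and a fixed power of $\nu$, and $e$ has frequencies at most $\nu^{-5}$. Therefore
\[
\|\psi\|_{C^k}+\|\chi\|_{C^k}\le\nu^{-\kappa'_k}\|e\|_{L^2}
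\]
for small $\nu$, with absolute exponents $\kappa_k'$.

\subsection{Proof of Proposition~\ref{prop:control}: conclusion}
Let $\mathsf b$ be smooth and $1$-periodic, with mean one and support in $[0,2^{-n-4}]+\Z$. Put
\[
\mathsf h:=\nu^{\kappa_1'+40},\qquad\omega^e:=\Delta\psi,\qquad\chi^e:=\chi\,\mathsf b(y/\mathsf h).
\]
Let $S_n$ be the union of $S'$ and $[-r_n,r_n]\cap\mathsf h([0,2^{-n-4}]+\Z)$. It satisfies the requirements of $(\mathrm H_n)$, and the $C^k$ bounds hold with absolute exponents.

By \eqref{eq:two}, $\mathcal Ee=\cA(\chi^e-\chi)$. One integration by parts in $y$ gives $\|\chi^e-\chi\|_{H^{-1}}\le C\mathsf h\|\chi\|_{C^1}$. Since $\cA$ is a differential operator of order four, \eqref{eq:Ltilde} yields
\[
\|\nu^{-10}\Pi\tilde L^{-1}\mathcal Ee\|_{L^2}\le C\nu^{-35}\|\mathcal Ee\|_{H^{-5}}\le C\nu^5\|e\|_{L^2}.
\]
This proves \eqref{eq:half}. Every step is continuous in $W$. \qed

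\section{Estimates on the vertical velocity}\label{sec:scalar}

We prove Proposition~\ref{prop:scalar}, writing $V=V^a$ and $\theta=\theta^a$. The main point is that $\theta$ is small when it returns to the source:
\begin{equation}\label{eq:return}
\sup_{y=2}|\theta|\le C\eta\,\|\theta\|_{L^\infty}.
\end{equation}
Here $C$ is absolute, and $\eta>0$ is a small absolute constant chosen at the end. The parameters are fixed in the order $\eta$, $r$, $P$. To prove \eqref{eq:return} we pair backward trajectories whose delays differ by $P$, and we use $\theta(t+P)=-\theta(t)$.

\subsection{Backward trajectories}
Unroll the torus in $y$. Given a starting point $(t_0,z_0)$, let
\[
dX_s=-V(t_0-s,X_s)\,ds+db(s),\qquad X_0=z_0,
\]
where $b$ is $\sqrt{2\nu}$ times a planar Brownian motion. Then $\theta(t_0-s,X_s)$ is a martingale until $X$ leaves $\{-2<y<3\}$. Outside an event of negligible probability, this exit occurs before time $\nu^{-2}$, and
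\begin{equation}\label{eq:BM}
|b(s)-b(s')|\le\ell\sqrt{\nu|s-s'|}+\nu\qquad\text{for }s,s'\le\nu^{-2},\ |s-s'|\le10 .
\end{equation}
The bound on the exit time follows from the Poincar\'e inequality in the strip and Nash's estimate. On this event $X$ never crosses upwards a band of height $d$ on which $V=e_2$. A trajectory starting at $y=2$ therefore visits the sections $1,\dots,J$ in order.

The coordinates
\[
\pp:=x/d,\qquad\qq:=(x+y-t)/d
\]
are constant along the flow where $V=e_2$. The \emph{label} for stage $j$ is $\pp$ if $j-j_*$ is even, and $\qq$ otherwise. Consider the uncorrected field $V^0$ without noise. Up to a negligible error, passage through stage $j$ adds a constant to the label $\xi$, and adds $\pm\tau_j(\xi)$ plus a constant to the other coordinate. Here $\tau_j$ is the sum of the delays of the rows and chains in the stage. The strips of $S_{n-1}$ contribute nothing, because $W$ is admissible.

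Call a label \emph{exceptional} for stage $j$ if it is singular for one of its rows or chains, or if it is a critical point of $\tau_j$. The absorbers have fixed phases, and $\tau_j$ is strictly convex between singular labels. So the number of exceptional labels modulo $2\pi$ is bounded by an absolute constant. Put
\[
\delta_{j_*}:=\eta,\qquad\delta_j:=\ell^{-4}\quad(j\ne j_*),
\]
and let $I_j(k)\subset\R$ be the set of labels at distance more than $k\delta_j$ from the exceptional ones.

By Lemma~\ref{lem:delay}, for $j\ne j_*$ we have on $I_j(1)$ the bounds $|\tau_j'|\ge cK\ell^{-4}$ and $|\tau_j|+|\tau_j'|+|\tau_j''|\le K\ell^C$. By Lemma~\ref{lem:delay} and \eqref{eq:length}, on $I_{j_*}(1)$ we have
\begin{equation}\label{eq:slab}
|\tau_{j_*}'|\ge c_\eta\,r/d,\qquad|\tau_{j_*}|+|\tau_{j_*}'|+|\tau_{j_*}''|\le C_\eta\,r/d,
\end{equation}
where $c_\eta$ and $C_\eta$ depend only on $\eta$. The absorbers do not affect these constants for small $\nu$, since their number does not depend on $\nu$. We fix $A_1$ so large that, with $\Lambda:=\ell^{A_1-5}\ge\ell^{10}$,
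\begin{equation}\label{eq:expand}
|\tau_j'|\ge\Lambda,\qquad|\tau_j''|\le\ell^{-10}\Lambda\,|\tau_j'|\qquad\text{on }I_j(1),\text{ for all }j .
\end{equation}

If the labels stay in the sets $I_j(1)$, passage through all stages takes time at most $C'_\eta r$. Put $T:=(C_\eta'+12)r$ and fix $r\le1/100$ so small that $(C_*+1)T\le1/2$.

We say that stage $j$ is \emph{good} for $X$ if its label lies in $I_j(4)$ when it first hits section $j$. Otherwise the stage is \emph{bad}.

\subsection{Passage with frozen noise}\label{ssec:frozen}
Start on section $i$ and run for time $d$. Up to a negligible event, $X$ remains in the band around the section, so its position is Gaussian. Restart time and $b$ at this moment. Condition on $b$, subject to \eqref{eq:BM}, and on the coordinate that is not the label for stage $i$. The label $\xi$ is then Gaussian, with standard deviation $\sigma\approx\sqrt{\nu/d}$. We call its law $\gamma$ and discard the negligible set at distance more than $\ell\sigma$ from its mean. On the remaining set, the density of $\gamma$ changes by a factor $1+o(1)$ over distances $\nu^5$.

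The curve $Y:=X-b$ solves the ODE with field $-V(t_0-s,Y+b(s))$. Its coordinates $(\pp,\qq)$ are constant between stages. The field differs from $-V^0$ by $\ell^C\sqrt\nu$ in each spatial $C^k$ norm.

Along streamlines with label in $I_j(1)$, the flow of $V^0$ has derivatives $\prec1$. Indeed, in a stack of parallel rows or in a chain, the flow is a translation in the coordinates given by the stream function and the travel time, and Lemma~\ref{lem:delay} controls these coordinates. In $S_{n-1}$ it is the flow of a fixed smooth field. By variation of constants, the passage map of $Y$ through stage $j$ is therefore $O(\nu^{1/4})$-close in $C^1$ to the map described above.

For $j\ne j_*$ we need a finer comparison. Let $s_j$ be the time at which $Y$ crosses section $j$, and let $\beta_j$ be the difference between the labels of $X$ and $Y$ at that time. The passage lasts at most $d\ell^C$ and amplifies errors by at most $\ell^C$, with $C$ independent of $A_2$. By \eqref{eq:BM}, if $A_2$ is large,
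\begin{equation}\label{eq:fine}
\text{the passage map is the one with }\tau_j(\,\cdot+\beta_j)\text{ in place of }\tau_j,\text{ up to an error }o(\sqrt\nu/d).
\end{equation}

Let $\xi_k=\xi_k(\xi)$ be the label of $Y$ before stage $k$, so that $\xi_i=\xi$. Let $\xi_{i-1}$ be the frozen coordinate, and let $\xi_{J+1}$ be the final value of $\qq$. As long as the labels lie in the sets $I_k(1)$,
\[
\xi_{k+1}=\xi_{k-1}\pm\tau_k(\xi_k)+\mathrm{const}+O(\nu^{1/4}).
\]
Differentiating and using \eqref{eq:expand}, we obtain inductively
\begin{equation}\label{eq:der}
\frac{d\xi_{k+1}}{d\xi}=\pm\tau_k'(\xi_k)\,\frac{d\xi_k}{d\xi}\,\big(1+O(\Lambda^{-2})\big).
\end{equation}
Prescribe for each of $\xi_i,\dots,\xi_{k-1}$ the component of the corresponding set $I_j(1)$ in which it lies. The resulting set of $\xi$ is an interval, on which $\xi_k$ is strictly monotone. A change of $\xi_k$ by $a$ within this interval changes $\xi_j$, for $j<k$, by at most $(2/\Lambda)^{k-j}|a|$. Note that $(2/\Lambda)^{m-1}\le\nu^{10}$.

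\begin{lemma}\label{lem:run}
Let $j=i+m\le J$. For every starting point on section $i$, the probability that stages $i,\dots,j-1$ are good and stage $j$ is bad is at most $C\delta_j$.
\end{lemma}

\begin{proof}
On this event, $\xi_k\in I_k(3)$ for $i\le k<j$ and $\xi_j\notin I_j(5)$. Given such a $\xi$, vary it so that $\xi_j$ runs through the period $[2\pi l,2\pi(l+1))$ containing it. The earlier labels move by $O(1/\Lambda)$, so they remain in $I_k(1)$. The resulting intervals of $\xi$ are pairwise disjoint or equal, and they have length at most $\nu^{5}$. On each of them, both $d\xi_j/d\xi$ and the density of $\gamma$ vary by a factor at most $2$, by \eqref{eq:expand} and \eqref{eq:der}. So the event has relative measure at most $C\delta_j$ in each interval.
\end{proof}

\begin{lemma}\label{lem:phase}
The translations of stages $1,\dots,m^3$ can be chosen, independently of $W$, so that the following holds. For every starting point on $y=2$, the stages $j_*-m,\dots,J$ are all good with probability at least $1-C\eta$.
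\end{lemma}

\begin{proof}
Kill the process if, after reaching the line at distance $2d$ above section $1$, it returns to the top of the band around that section. This has negligible probability. The killed process, up to section $k\le m^3+1$, depends only on the translations of the stages before $k$.

Choose the translations independently and uniformly. Whatever the past, each stage is then bad with probability at most $C\ell^{-4}$. So a block of $m$ consecutive stages contains a bad one with conditional probability at most $1/2$. For each starting point on section $1$, the probability of surviving and having a bad stage in each of the $m^2$ blocks is at most $2^{-m^2}$.

Average over the starting point $(\pp,\qq)$ modulo $2\pi\Z^2$, and fix translations for which the averaged probability is at most $2^{-m^2}$. From any point at distance $2d$ above section $1$, the killed process hits the section with a density at most $\nu^{-C}$ modulo $2\pi\Z^2$. Hence, for every starting point, some block consists of good stages, except with negligible probability.

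After such a block, the first bad stage would be preceded by $m$ good ones. By Lemma~\ref{lem:run} and the strong Markov property, this has probability at most $C\sum_j\delta_j\le C\eta+CJ\ell^{-4}$. The last term tends to zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scalar}: cancellation}

\begin{lemma}\label{lem:cancel}
Let $P$ be small depending on $\eta$ and $r$, and let $i:=j_*-m$. At every point $(t_0,z_0)$ of section $i$,
\[
|\theta(t_0,z_0)|\le\big(C\eta+\mathbb P\{\text{one of the stages }i,\dots,J\text{ is bad}\}\big)\|\theta\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Freeze the noise as in Section~\ref{ssec:frozen}. Let $\Theta(\xi)$ be the value of $\theta$ on the trajectory at time $T$. Until that time the trajectory stays in $|y|<1$. So $\theta(t_0,z_0)$ is the expectation of $\int\Theta\,d\gamma$, up to a negligible multiple of $\|\theta\|_{L^\infty}$. For small $P$, outside an event of probability $\eta$,
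\begin{equation}\label{eq:osc}
|b(s)-b(s')|\le\eta\sqrt\nu\qquad\text{for }s,s'\le1,\ |s-s'|\le2P .
\end{equation}
We assume this. Let $\mathscr G$ be the set of $\xi$ with $\xi_k\in I_k(3)$ for $i\le k\le J$. It contains every $\xi$ for which all these stages are good.

\emph{Step 1: A pairing.}
Put $\pi_k:=P/d\in2\pi\Z$ if $k-j_*$ is positive and odd, and $\pi_k:=0$ otherwise. For $\xi\in\mathscr G$ we look for $\xi'$ such that the differences
\[
\Delta_k:=\xi_k(\xi')-\xi_k(\xi)-\pi_k
\]
are small and $\Delta_{J+1}=0$.

Start from $\xi'=\xi$ and move $\xi'$ until $\Delta_{j_*+1}=0$. By \eqref{eq:slab} this changes $\xi_{j_*}$ by at most $2P/(c_\eta r)$, which is less than $\eta/2$ for small $P$. The recursion then gives $|\Delta_{j_*+2}|\le1$. Move $\xi'$ again until $\Delta_{j_*+2}=0$, and continue up to $\Delta_{J+1}$. Each of these later moves changes the last label by at most $1$ and the earlier ones geometrically less. In the end
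\[
\Delta_{J+1}=0,\qquad|\Delta_{j_*}|\le\frac{2P}{c_\eta r}+o(1),\qquad|\Delta_k|\le\frac C\Lambda\quad(k\ne j_*),\qquad|\xi'-\xi|\le\nu^{10},
\]
and all labels have remained in the sets $I_k(1)$.

The map $\xi\mapsto\xi'$ is injective. Indeed, $\xi'$ determines both $\xi_{J+1}(\xi)$ and the components containing the labels of $\xi$, and these determine $\xi$ by monotonicity. By \eqref{eq:der}, its derivative is
\[
\frac{d\xi'}{d\xi}=(1+o(1))\prod_{k=i}^J\frac{\tau_k'(\xi_k(\xi))}{\tau_k'(\xi_k(\xi'))}=1+O\Big(\frac{C_\eta P}{c_\eta^2r}\Big)+o(1).
\]
For small $P$ this is $1+O(\eta)$. So the map preserves $\gamma$ up to a factor $1+O(\eta)$.

\emph{Step 2: The endpoints.}
After stage $j_*$, the two trajectories cross each section at times differing by $P+O(d)$. By \eqref{eq:osc}, their values of $\beta_k$ differ by at most $2\eta\sqrt\nu/d$. Thus \eqref{eq:fine} and \eqref{eq:expand} give, for $j_*+2\le k\le J$,
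\[
|\Delta_k|\le2\eta\sqrt\nu/d+\Lambda^{-1}\big(|\Delta_{k-1}|+|\Delta_{k+1}|+o(\sqrt\nu/d)\big).
\]
Since $\Delta_{J+1}=0$ and $|\Delta_{j_*+1}|\le1$, iterating this inequality gives $|\Delta_J|\le C\eta\sqrt\nu/d$. So the final values of $\pp$ differ by $O(\eta\sqrt\nu/d)$, and those of $\qq$ differ by exactly $P/d$. The positions $z,z'$ at time $T$ therefore satisfy
\[
|z'-z-Pe_2|\le C\eta\sqrt\nu .
\]

Both points lie in $-1<y<-8r$, and we may assume $P\le\min(r,\eta)$. In a frame moving with velocity $e_2$, the function $\theta$ solves the heat equation near these points during the preceding unit of time. Interior estimates give $\sqrt\nu\,|\nabla\theta|+|D\theta|\le C\|\theta\|_{L^\infty}$ there. Since $\theta(t,z+Pe_2)=-\theta(t+P,z+Pe_2)$, we conclude that
\[
|\Theta(\xi')+\Theta(\xi)|\le C\eta\|\theta\|_{L^\infty}.
\]

\emph{Step 3: Conclusion.}
Let $\mathscr G'$ be the image of $\mathscr G$ under the pairing. By Steps 1 and 2,
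\[
\Big|\int_{\mathscr G}\Theta\,d\gamma+\int_{\mathscr G'}\Theta\,d\gamma\Big|\le C\eta\|\theta\|_{L^\infty},\qquad\gamma(\mathscr G')\ge\gamma(\mathscr G)-C\eta .
\]
Hence $|\int\Theta\,d\gamma|\le(C\eta+1-\gamma(\mathscr G))\|\theta\|_{L^\infty}$. Taking expectations proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scalar}: conclusion}
Stop the martingale at section $j_*-m$. Lemmas~\ref{lem:phase} and \ref{lem:cancel} then give \eqref{eq:return}.

Let $\Gamma(y)$ be concave, with $\Gamma(2)=0$, $\Gamma'=\|g_0\|_{L^\infty}$ on $[2,4]$ and $\Gamma'=0$ for $y\ge5$. Since $V=e_2$ on $[2,5]$, we have $(D_V-\nu\Delta)\Gamma\ge|g|$ on the strip $2\le y\le2+2\pi$. The maximum principle and \eqref{eq:return} give
\[
\|\theta\|_{L^\infty}\le C\eta\|\theta\|_{L^\infty}+3\|g_0\|_{L^\infty}.
\]
For small $\eta$ this is the first assertion of the proposition.

On $2\le y\le5$ put
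\[
\theta_0:=\cos x\,\cos\big(\pi(y-t)/P\big)\int_2^yg_0,
\]
so that $D\theta_0=g$ and $(D-\nu\Delta)(\theta-\theta_0)=\nu\Delta\theta_0$. The maximum principle gives
\[
|\theta-\theta_0|\le C\eta+Ce^{(y-5)/\nu}+\nu\|\Delta\theta_0\|_{L^\infty}(y-2).
\]
A direct computation gives $\langle g\theta_0\rangle=1/(16\pi)$. Therefore $\langle g\theta\rangle\ge1/(16\pi)-C\eta-o(1)$, which exceeds $1/60$ for small $\eta$. \qed

\appendix
\section{Existence of the rows and chains}

\subsection{Point vortices}
On the cylinder, take vortices of circulation $\pm4\pi$ at $z_\pm$, with background stream function $x+y$. They are in equilibrium when $\cot((z_+-z_-)/2)=1-i$. The derivative of $\cot$ does not vanish there, so the equilibrium is nondegenerate modulo translations.

For the chains we use the Dirichlet Green function of $H$,
\[
\mathsf G(z,z')=-\frac1\pi\sum_{k\ge1}\frac{\sin kx\,\sin kx'}k\,e^{-k|y-y'|}.
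\]
Fix a small $\gamma>0$. For $0\le j\le2N$, place at $z_j$ a vortex of circulation $\Gamma_j=4\pi$ if $j$ is even, and $\Gamma_j=-4\pi\gamma$ if $j$ is odd. Equilibria in the stream $e_2$ are the critical points of
\[
\mathcal W=\sum_j\Big(\Gamma_jx_j-\frac{\Gamma_j^2}{4\pi}\log\sin x_j\Big)+\sum_{i<j}\Gamma_i\Gamma_j\mathsf G(z_i,z_j).
\]
Use the variables $x_j$ for even $j$, $w_j:=(\pi-x_j)/\gamma$ for odd $j$, and $t_j:=\gamma^{-2}e^{-(y_{j+1}-y_j)}$. In these variables the second sum equals
\[
16\pi\gamma^4\sum_{j\text{ odd}}\Big[w_j\big(t_{j-1}\sin x_{j-1}+t_j\sin x_{j+1}\big)-t_{j-1}t_j\sin x_{j-1}\sin x_{j+1}\Big]
\]
plus terms of order $\gamma^6$, which decay geometrically in $|i-j|$.

Consider the map $(\partial_{x_j}\mathcal W,\gamma^{-2}\partial_{w_j}\mathcal W,\gamma^{-4}\partial_{t_j}\mathcal W)$ on $\ell^\infty$. As $\gamma\to0$ it converges in $C^1$, uniformly in $N$. The first two groups of components of the limit are $4\pi(1-\cot x_j)$ and $4\pi(1-1/w_j)$. The third group is the gradient in $t$ of the displayed sum divided by $\gamma^4$. The limit vanishes at
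\[
x_j=\pi/4,\qquad w_j=1,\qquad t_j=\sqrt2 .
\]
Its differential there is block triangular, with uniformly bounded inverse. So for small $\gamma$ there is an equilibrium that is nondegenerate in $\ell^\infty$, uniformly in $N$.

After odd reflection, each vortex forms a dipole with its image. As $\gamma\to0$, the function $v_2+iv_1$ converges near the even dipoles, and after dilation by $1/\gamma$ near the odd dipoles, to
\begin{equation}\label{eq:explicit}
1+\frac2{1-\sqrt2\cos z}\qquad\text{and}\qquad1+\frac4{z^2-1},
\end{equation}
respectively. Away from the dipoles it converges to $1$. Each function in \eqref{eq:explicit} has exactly two zeros. They are simple and lie on the axis of symmetry, where they remain under symmetric perturbations. For both flows, the stream function is strictly monotone on the vertical half-line above a vortex, and it crosses there the value it takes on the axis. The derivative of the first function has no zeros in $1\le y\le2$, and its first harmonic at infinity is nonzero. We now fix $\gamma$ so small that these properties persist.

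\subsection{Proof of Proposition~\ref{prop:rows}}
Let $F$ be smooth and nondecreasing, with $F=0$ on $(-\infty,0]$, $F>0$ on $(0,\infty)$ and $F=1$ on $[1,\infty)$. For $a>1$, let $U_a$ be the radial solution of $-\Delta U=F(U)$ with $U(0)=a$. Its mass $\int F(U_a)$ is a smooth function of $a$ and is at least $4\pi(a-1)$. We can therefore choose $a$ at which the derivative of the mass is nonzero. After rescaling $F$ and $U=U_a$, the function $\Omega_*:=F(U)$ has mass one and support $\overline{B_1}$, and it is constant near the origin.

Let $\mathcal K$ be convolution with $\frac1{2\pi}\log|\xi|$. Consider the linear map on $C(\overline{B_2})\times\R\times\R^2$ given by
\begin{equation}\label{eq:linear}
(\zeta,c,b)\mapsto\Big(\zeta-F'(U)(c-\mathcal K\zeta+b\cdot\xi),\ \int\zeta,\ \int\xi\zeta\Big).
\end{equation}
It is Fredholm of index zero. For an element of its kernel, $\phi:=c-\mathcal K\zeta+b\cdot\xi$ solves $-\Delta\phi=F'(U)\phi$ in the plane. We examine the angular modes of $\phi$.
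\begin{itemize}
\item The radial part is a multiple of $\partial_aU_a$. It vanishes, because $\int\zeta=0$ and the derivative of the mass is nonzero.
\item The first mode is a combination of $\partial_1U$ and $\partial_2U$. These decay, so $b=0$, and then $\int\xi\zeta=0$ forces the combination to vanish.
\item The higher modes vanish by Sturm comparison with $-U'>0$.
\end{itemize}
Hence \eqref{eq:linear} is invertible.

For positions $z_j$ near a point vortex equilibrium, we seek a vorticity
\[
\omega=\sum_j\Gamma_j\epsilon^{-2}\Omega_j\big((z-z_j)/\epsilon\big).
\]
Let $\Psi$ be its stream function, including the background. For later use we allow small sources $G_j$ supported in $B_2$, and we solve in $B_2$
\begin{equation}\label{eq:core}
\Omega_j=F\big(c_j-\Gamma_j^{-1}\Psi(z_j+\epsilon\xi)+b_j\cdot\xi\big)+G_j,\qquad\int\Omega_j=1,\qquad\int\xi\,\Omega_j=0 .
\end{equation}
Near $z_j$ we have $\Gamma_j^{-1}\Psi=\mathcal K\Omega_j+\mathrm{const}+O(\epsilon)$. This holds in $C^1$ with respect to all the variables, and uniformly in $N$ by the exponential decay of $\mathsf G$. The implicit function theorem in $\ell^\infty$ gives a solution $(\Omega_j,c_j,b_j)$ that depends smoothly on the positions and the sources. When $G_j=0$, we have $\Omega_j=\Omega_*+O(\epsilon)$ in every $C^k$.

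Multiply $\Omega_j-G_j$ by the gradient of the argument of $F$ in \eqref{eq:core}, and integrate. With $G:=\sum\Gamma_j\epsilon^{-2}G_j((\cdot-z_j)/\epsilon)$, the result is
\begin{equation}\label{eq:force}
\epsilon^{-1}\Gamma_j^2\,b_j\int(\Omega_j-G_j)=\mathcal F_j-\int_{B_{2\epsilon}(z_j)}G\,\nabla\Psi,\qquad\mathcal F_j:=\int_{B_{2\epsilon}(z_j)}\omega\,\nabla\Psi .
\end{equation}
The logarithmic self-interaction does not contribute to $\mathcal F_j$. So $\mathcal F_j$ converges in $C^1$ to the point vortex force as $\epsilon\to0$. On the cylinder, $\mathcal F_++\mathcal F_-=0$. In $H$, the vertical components $\mathcal F_j^y$ sum to zero, and $\sum_{j>i}\mathcal F_j^y$ contains only interactions across the $i$-th gap. This sum therefore converges in $C^1$ to $-t_i\partial_{t_i}\mathcal W$, uniformly in $i$ and $N$.

By nondegeneracy, for one small $\epsilon$ independent of $N$ we can choose the positions so that all $\mathcal F_j$ vanish when $G=0$. Then $b_j=0$, and $\Psi$ is a profile. As cores we take the discs bounded by the streamlines of radius about $3\epsilon/2$. Property (c) follows from the closeness of $\Omega_j$ to $\Omega_*$. Near a core the velocity is dominated by that of its own vortex, and elsewhere it is close to the point vortex velocity. Properties (a), (b) and (d) thus follow from the properties of \eqref{eq:explicit} and the maximum principle. \qed

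\subsection{Proof of Lemma~\ref{lem:lin}}
Differentiate \eqref{eq:core} and \eqref{eq:force} at the chain, with respect to the source in the direction $G$ and with respect to the positions. The derivatives of all the $b_j$ vanish if the derivative of each $\mathcal F_j$ equals $\int_{A_j}G\,\nabla\Psi_N$. The vertical components of these vectors sum to zero by hypothesis, and their partial sums are $O(N+1)\|G\|_{C^0}$.

By the uniform nondegeneracy in the variables $(x_j,w_j,t_j)$, there is a variation of the positions that achieves this, of size $O((N+1)^2)\|G\|_{C^0}$. Let $\zeta$ be the corresponding variation of $\omega$. It has zero integral on each core and solves $\zeta=F_j'(\Psi_N)(\psi-c_j)+G$ for some constants $c_j$. In particular it is supported in the annuli. The $C^k$ bounds follow from this equation by elliptic regularity. \qed

\end{document}
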